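\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title[The poset of Galois extensions]{Reconstructing global fields from\\[1mm] the poset of their Galois extensions}
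\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We prove that a global field is determined by the abstract partially ordered set of its finite Galois extensions, and that every isomorphism of such posets comes from a unique isomorphism of fields. This follows from a theorem that recovers a profinite group from the inclusions between its open normal subgroups. The theorem applies to absolute Galois groups of Hilbertian fields, to non-abelian free profinite groups and to profinite surface groups.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask how much of a field is remembered by the inclusions between its Galois extensions. For a field $K$, let $\cG(K)$ be the set of finite Galois extensions of $K$ inside a separable closure. We regard it as a bare poset, whose elements carry no degree, no Galois group and no ramification data. It is opposite to the poset $\cN(G_K)$ of open normal subgroups of the absolute Galois group $G_K$. We show that $\cN(G)$ determines $G$ within a large class of profinite groups, and that every isomorphism between two such posets is induced by an isomorphism of groups. It follows that $\cG(K)$ determines a global field $K$, that $\cG(\Q)$ has no non-trivial automorphism, and that the automorphism group of the poset of regular dessins d'enfants is $\Out(\widehat F_2)$. The precise statements are Theorems \ref{THM} and \ref{FIELDS}.

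\medskip

The background is the theorem of Neukirch and Uchida that a global field is determined by its absolute Galois group (\cite{Neu}, \cite{U1}, \cite{U2}; see also Ikeda \cite{Ikeda}). For number fields, much smaller quotients of $G_K$ are known to suffice. These include the prosolvable quotient (Uchida \cite{U3}), the three-step solvable quotient (Sa\"{\i}di and Tamagawa \cite{ST}), and the pro-$\ell$-by-cyclotomic and tame quotients (Karshon and Shusterman \cite{KS}). All these results start from an isomorphism of groups. Here we discard the group law. Small parts of $\cG(K)$ then say very little:
\begin{itemize}
\item the part below one Galois extension reveals neither its degree nor whether it is abelian: every simple group gives a chain with two elements, and both $C_4$ and $S_3$ give a chain with three;
\item there are non-isomorphic imaginary quadratic fields with isomorphic posets of abelian extensions, by Onabe \cite{Onabe};
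\item $\Q(\sqrt{-11})$ and $\Q(\sqrt{-19})$ have isomorphic posets of Galois extensions of nilpotency class at most two, by Koymans and Pagano \cite{KP}.
\end{itemize}

We recover the Galois group $E$ of an extension from the part of the poset that lies \emph{above} it. Minimal extensions come in families that correspond to simple $E$-modules, so the poset knows the number of conjugacy classes of $E$. In the same way it knows this number for the groups $W\rtimes E$. When the characteristics of the summands of $W$ vary, these numbers are the values of a polynomial, whose coefficients count commuting pairs in $E$. This allows us to compare orbits of vectors for two groups with the same poset. The group law finally appears in the symmetry group of one orbit.

\medskip

The closest earlier work concerns the natural map
$$\Out(G)\longrightarrow \Aut(\cN(G)).$$
Its injectivity for $G=G_\Q$ is the step that leads from the work of Neukirch to that of Ikeda and Uchida. Jarden \cite{J} proved injectivity for non-abelian free profinite groups. Jarden and Ritter \cite{JR} proved it for their pseudo-$p$-free groups, which include the groups with at least two more generators than relations; see \cite{MST} for recent developments. What we add is surjectivity, and its version for two different groups. We have not found this question stated in print, and we know of no earlier answer for $G_\Q$ or for $\widehat F_2$. The lattice of \emph{all} subgroups of a discrete group is a classical subject \cite{Schmidt}. In particular, Sadovskii proved that every lattice isomorphism of a non-abelian free group comes from a group isomorphism (see \cite{Schmidt}, Chapter 7), and we obtain a profinite analogue as a by-product.

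Some of our tools are familiar. Regular modules over finite quotients were used by Uchida and by Jarden and Ritter, and our hypothesis on $G$ is a relative of pseudo-$p$-freeness and of Solomatin's ``regular layers'' \cite{Sol}. The class number formula in Lemma \ref{finite} is standard in the study of coprime actions. The idea that orbits on tuples determine a permutation group goes back to Krasner and Wielandt.

We leave two questions open. Does $\cN(G_K)$ characterize $G_K$ among all profinite groups? And is every automorphism of the lattice of all normal subgroups of a discrete free group induced by an automorphism of that group?

\section{Preliminaries}

We first collect some facts on finite groups, and then define the class of profinite groups that we work with.

Homomorphisms and modules of profinite groups are continuous, and modules are finite unless stated otherwise. We write $\cO(G)$ for the poset of open subgroups of a profinite group $G$, and $\cN(G)$ for the poset of open normal subgroups. Both are lattices, so order isomorphisms preserve intersections and joins. The kernel of a module or of a character of a finite quotient of $G$ is regarded as an element of $\cN(G)$.

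Let $E$ be a finite group. We write $k(E)$ for its number of conjugacy classes and $\Irr(E)$ for its set of irreducible complex characters. For $\chi\in\Irr(E)$ and $B\le E$, put
$$d_\chi(B)=\langle \chi|_B,1\rangle .$$
Let $p\equiv1 \bmod |E|$ be a prime. Then $\F_p[E]$ is semisimple and its simple modules are absolutely simple. After a choice of embedding $\F_p^*\to\C^*$, they correspond to $\Irr(E)$ through their Brauer characters. If $V$ corresponds to $\chi$, then $\dim V^B=d_\chi(B)$ for every subgroup $B$.

\begin{lemma}\label{finite}
Let $E$ be a finite group.
\begin{enumerate}
\item[(a)] For $B\le E$ we have $[E:B]=\sum_{\chi}\chi(1)d_\chi(B)$. If $B$ is cyclic and $B_1\le E$ satisfies $d_\chi(B_1)=d_\chi(B)$ for all $\chi\in\Irr(E)$, then $B_1$ is conjugate to $B$.
\item[(b)] If $E$ is non-abelian, the kernels of its non-linear irreducible characters have trivial intersection.
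\item[(c)] If $W$ is an $E$-module of order prime to $|E|$, then
$$k(W\rtimes E)=\frac1{|E|}\sum_{\substack{g,h\in E\\ gh=hg}}\bigl|W^{\langle g,h\rangle}\bigr| .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The permutation character of $E$ on $E/B$ is $\sum_\chi d_\chi(B)\chi$, which gives the formula. If $B_1$ has the same permutation character, then $|B_1|=|B|$ and a generator of $B$ fixes a point of $E/B_1$.

(b) Suppose that $g\neq1$ lies in all these kernels. In the sum $\sum_\chi\chi(1)\chi(g)=0$, the linear characters contribute $0$ or $|E^{\rm ab}|$, and the others contribute a positive amount. This is absurd.

(c) The conjugacy classes of $W\rtimes E$ over the class of $g\in E$ correspond to the orbits of $C_E(g)$ on $W/(g-1)W\cong W^{\langle g\rangle}$. Count these orbits by Burnside's lemma and sum over the classes of $E$.
\end{proof}

\begin{definition}\label{def:wreath}
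A profinite group $G$ has the \emph{wreath property} if for every $N\in\cN(G)$ the following holds for all sufficiently large primes $p$:
\begin{equation}\label{W}
\text{there is } M\in\cN(G) \text{ with } M\le N \text{ and } N/M\cong\F_p[G/N] \text{ as a $G$-module.}
\end{equation}
\end{definition}

Suppose that $p\nmid[G:N]$. By the Schur--Zassenhaus theorem, the group $G/M$ in \eqref{W} is then the wreath product $C_p\wr(G/N)$. For every $\F_p[G/N]$-module $V$, restriction gives $H^1(G,V)\cong\Hom_G(N,V)$. By semisimplicity, \eqref{W} is therefore equivalent to
\begin{equation}\label{H1}
\dim_{\F_p}H^1(G,V)\ \ge\ \dim_{\F_p}V\quad\text{for every simple $\F_p[G/N]$-module } V .
\end{equation}

\begin{proposition}\label{examples}
The following groups have the wreath property:
\begin{enumerate}
\item[(a)] absolute Galois groups of Hilbertian fields;
\item[(b)] free profinite groups of rank at least two, and profinite completions of groups with $d$ generators and at most $d-2$ relators, such as orientable surface groups of genus at least two;
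\item[(c)] open subgroups and maximal prosolvable quotients of groups with the wreath property.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Over a Hilbertian field, every finite split embedding problem with abelian kernel has a surjective solution (\cite{FJ}, \S16.4).

(b) A cocycle with values in $V$ is given by $d$ elements of $V$, subject to one $V$-valued linear equation for each relator. So the cocycles have dimension at least $2\dim V$, while the coboundaries have dimension at most $\dim V$. For a free profinite group of infinite rank, there are infinitely many cocycles. In both cases \eqref{H1} holds.

(c) Let $G$ have the wreath property, let $H\le G$ be open, let $N_0\in\cN(H)$, and let $N$ be the core of $N_0$ in $G$. The module in \eqref{W} is free over $\F_p[H/N]$. For large $p$, every simple $\F_p[H/N_0]$-module $V$ thus satisfies $\dim H^1(H,V)=\dim\Hom_H(N,V)\ge\dim V$. For the prosolvable quotient, note that $G/M$ in \eqref{W} is solvable whenever $G/N$ is.
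\end{proof}

\section{The main theorem}

\begin{theorem}\label{THM}
Let $G$ and $G'$ be profinite groups with the wreath property. The following are equivalent:
\begin{enumerate}
\item[(i)] the posets $\cN(G)$ and $\cN(G')$ of open normal subgroups are isomorphic;
\item[(ii)] the posets $\cO(G)$ and $\cO(G')$ of open subgroups are isomorphic;
\item[(iii)] the profinite groups $G$ and $G'$ are isomorphic.
\end{enumerate}
Every isomorphism in \textup{(i)} is induced by an isomorphism $G\to G'$, which is unique up to an inner automorphism. Every isomorphism in \textup{(ii)} is induced by a unique isomorphism $G\to G'$, and for this it is enough that one of the two groups has the wreath property.
\end{theorem}

An isomorphism of fields $K\to L$ extends to separable closures. The resulting map $\cG(K)\to\cG(L)$ does not depend on the extension.

\begin{theorem}\label{FIELDS}
Let $K$ and $L$ be two global fields, or two finitely generated fields of characteristic zero. Then every order isomorphism $\cG(K)\to\cG(L)$ is induced by a unique isomorphism of fields $K\to L$. For number fields, the same holds for the posets of finite solvable Galois extensions.
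\end{theorem}

\begin{remark}
In the last sentence, ``solvable'' cannot be replaced by ``abelian'' or by ``nilpotent of class at most two'', as the examples in the introduction show.
\end{remark}

Clearly (iii) implies (i) and (ii). Starting from (i), we match simple modules in Lemma \ref{modules} and commuting pairs in Proposition \ref{pairs}. Proposition \ref{quotients} shows that corresponding non-abelian finite quotients are isomorphic, and Propositions \ref{existence} and \ref{uniqueness} give the statement about (i). The statement about (ii) is deduced from it in Proposition \ref{allopen}. Theorem \ref{FIELDS} is proved in Section \ref{appl}.

\begin{notation}
In Sections \ref{S:modules}--\ref{S:limit}, the groups $G$ and $G'$ have the wreath property, and $N\mapsto N'$ is a fixed order isomorphism $\cN(G)\to\cN(G')$. We call a prime $p$ \emph{good for $N$} if $p\equiv1$ modulo $[G:N]\cdot[G':N']$ and \eqref{W} holds both for $(G,N)$ and for $(G',N')$. By Dirichlet's theorem, there are infinitely many such primes.
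\end{notation}

\section{Simple modules are visible}\label{S:modules}

Let $p$ be good for $N$, and let $V$ be a simple $\F_p[G/N]$-module. Put
$$\cC(N,V)=\{M\in\cN(G) : M\le N \text{ and } N/M\cong V\text{ as a $G$-module}\}.$$
This set is in bijection with the set of lines in $\Hom_G(N,V)\cong H^1(G,V)$. We call $V$ \emph{visible} if $\cC(N,V)$ has more than one element. By \eqref{H1}, the set $\cC(N,V)$ is never empty, and $V$ is visible whenever $\dim V\ge2$.

\begin{lemma}\label{modules}
There is a bijection $V\mapsto V'$ from the isomorphism classes of visible simple $\F_p[G/N]$-modules to those of visible simple $\F_p[G'/N']$-modules, such that
\begin{enumerate}
\item[(a)] $M\in\cC(N,V)$ if and only if $M'\in\cC(N',V')$;
\item[(b)] $\ker V'=(\ker V)'$. In particular, $V$ is trivial if and only if $V'$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_1\ne M_2$ be maximal among the elements of $\cN(G)$ strictly below $N$. Then $N/(M_1\cap M_2)=B_1\times B_2$, where $B_i\cong N/M_i$ is a minimal normal subgroup of $G/(M_1\cap M_2)$. Let $X\le B_1\times B_2$ be a normal subgroup of $G/(M_1\cap M_2)$ other than $1$, $B_1$, $B_2$ and $B_1\times B_2$. Then $X$ meets both factors trivially. So it commutes with both factors, and it projects isomorphically onto both. Hence $B_1$ and $B_2$ are abelian, and $X$ is the graph of an isomorphism of $G$-modules. Conversely, every such graph is normal.

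The number of elements strictly between $M_1\cap M_2$ and $N$ is therefore $2$, unless $N/M_1$ and $N/M_2$ are isomorphic to the same simple $G/N$-module $V$. In that case it is $|\End_G(V)|+1$, which equals $p+1$ exactly when $V$ has characteristic $p$. So the sets $\cC(N,V)$ with $V$ visible are the classes with more than one element of the equivalence relation ``$M_1=M_2$, or exactly $p+1$ elements lie strictly between $M_1\cap M_2$ and $N$''. This description uses only the order, and it is also valid in $G'$. It gives a bijection that satisfies (a).

For (b), fix $M\in\cC(N,V)$, and let $J\in\cN(G)$ contain $N$. It suffices to show that
$$J\le\ker V\iff\text{there is }X\in\cN(G)\text{ with }X\cap N=M\text{ and }XN=J .$$
If $X$ exists, then $X$ and $N$ both act trivially on $N/M$, hence so does $J$. If $J$ acts trivially, then $N/M$ is a central Sylow $p$-subgroup of $J/M$. It then has a unique complement $X/M$, which is normal in $G/M$.
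\end{proof}

\section{From simple modules to commuting pairs}

In this section we fix $N\in\cN(G)$, and put $E=G/N$ and $E'=G'/N'$.

\begin{lemma}\label{classnumbers}
Let $V_1,\dots,V_s$ be non-trivial visible simple $E$-modules whose characteristics are distinct and good for $N$. Put $W=\bigoplus V_i$ and $W'=\bigoplus V_i'$. Then
$$k(W\rtimes E)-k(E)=k(W'\rtimes E')-k(E').$$
\end{lemma}

\begin{proof}
Choose $M_i\in\cC(N,V_i)$ and put $M=\bigcap M_i$, so that $M'=\bigcap M_i'$. Then $N/M\cong W$ and $N'/M'\cong W'$. By Schur--Zassenhaus, $G/M\cong W\rtimes E$ and $G'/M'\cong W'\rtimes E'$.

Let $\ell$ be good for $M$. The left hand side counts the simple $\F_\ell[G/M]$-modules whose kernel does not contain $N$. Since the $V_i$ are non-trivial, $W$ lies in the commutator subgroup of $G/M$. So all these modules have dimension at least two, and are visible. The same applies to the right hand side. Now use Lemma \ref{modules} for $M$ and $\ell$.
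\end{proof}

\begin{proposition}\label{pairs}
Suppose that $E$ is non-abelian. Then $|E|=|E'|$, and there is a bijection $\chi\mapsto\chi'$ between the non-linear irreducible characters of $E$ and those of $E'$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\chi'(1)=\chi(1)$ and $\ker\chi'=(\ker\chi)'$.
\item[(b)] Let $(m_\chi)$ be a non-zero vector of integers, indexed by the non-linear $\chi\in\Irr(E)$. The number of commuting pairs $(g,h)$ in $E$ with $d_\chi(\langle g,h\rangle)=m_\chi$ for all $\chi$ equals the number of commuting pairs $(g',h')$ in $E'$ with $d_{\chi'}(\langle g',h'\rangle)=m_\chi$ for all $\chi$.
\end{enumerate}
In particular, $E'$ is non-abelian.
\end{proposition}

\begin{proof}
For every good prime $p$, identify the simple modules in characteristic $p$ with complex characters. Lemma \ref{modules} then gives a bijection $\chi\mapsto\chi'$ from a set $I\subseteq\Irr(E)\setminus\{1\}$ to a set $I'\subseteq\Irr(E')\setminus\{1\}$. It respects kernels, and the sets $I$ and $I'$ contain all non-linear irreducible characters. There are only finitely many possibilities for $I$, $I'$ and the bijection. Fix one that occurs for an infinite set $\Sigma$ of good primes.

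Consider the following polynomials in variables $(t_\chi)_{\chi\in I}$, where the sums run over the commuting pairs in $E$ and in $E'$:
$$P=\frac1{|E|}\sum_{(g,h)}\ \prod_{\chi\in I}t_\chi^{\,d_\chi(\langle g,h\rangle)},\qquad
P'=\frac1{|E'|}\sum_{(g',h')}\ \prod_{\chi\in I}t_\chi^{\,d_{\chi'}(\langle g',h'\rangle)} .$$
Given distinct primes $p_\chi\in\Sigma$, let $V_\chi$ be the simple module in characteristic $p_\chi$ that corresponds to $\chi$. Lemmas \ref{finite}(c) and \ref{classnumbers}, applied to $W=\bigoplus_{\chi\in I}V_\chi$, show that $P-P'$ takes the value $k(E)-k(E')$ at the point $(p_\chi)$. Splitting $\Sigma$ into $|I|$ disjoint infinite subsets, we see that $P-P'$ is constant on a product of infinite sets. Hence it is a constant polynomial.

By Lemma \ref{finite}(b), the kernels of the characters in $I$ intersect in $N$. So the kernels of those in $I'$ intersect in $N'$. It follows that $P$ and $P'$ each have a single term of highest degree, to which only the pair $(1,1)$ contributes. These terms are not constant, so they agree:
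$$\frac1{|E|}\prod_{\chi\in I}t_\chi^{\,\chi(1)}=\frac1{|E'|}\prod_{\chi\in I}t_\chi^{\,\chi'(1)} .$$
Thus $|E|=|E'|$ and $\chi(1)=\chi'(1)$. The bijection therefore restricts to a bijection of the non-linear characters, which satisfies (a). For (b), put $t_\chi=1$ for the linear $\chi\in I$, and compare the non-constant terms of $P$ and $P'$.
\end{proof}

\section{From commuting pairs to finite quotients}

\begin{proposition}\label{quotients}
If $N\in\cN(G)$ and $G/N$ is non-abelian, then $G/N\cong G'/N'$.
\end{proposition}

The proof occupies this section. We build three layers on top of $G/N$ and apply Proposition \ref{pairs} to the resulting group.

\begin{notation}\label{setup}
Put $\Gamma=G/N$ and $\Gamma'=G'/N'$. These groups have the same order $n$. Use the wreath property twice, with distinct primes $p,q\nmid n$, to find $N_1\le N$ such that
$$\Lambda:=G/N_1\cong C_q\wr\Lambda_0,\qquad\text{where }\Lambda_0=C_p\wr\Gamma .$$
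We regard $\Gamma\le\Lambda_0$ as subgroups of $\Lambda$. Put $\Lambda'=G'/N_1'$. By Proposition \ref{pairs}, $\Lambda'$ is non-abelian and $|\Lambda'|=|\Lambda|$. So the kernel of $\Lambda'\to\Gamma'$ has order prime to $n$.

The projection of the base group of $C_q\wr\Lambda_0$ to one coordinate gives a linear character with trivial stabilizer in $\Lambda_0$. It induces an irreducible character of $\Lambda$ whose restriction to $\Lambda_0$ is regular. Let $r$ be a prime that is good for $N_1$, and let $V$ be the corresponding simple $\F_r[\Lambda]$-module. Then $\dim V=|\Lambda_0|\ge2n$, and the restriction of $V$ to $\Gamma$ contains $\F_r[\Gamma]$.

By \eqref{H1}, there is $M\in\cN(G)$ with $M\le N_1$ and
$$A:=N_1/M\cong V\otimes U,\qquad \dim_{\F_r}U=2n,$$
where $\Lambda$ acts trivially on $U$. The group $M$ is an intersection of members of $\cC(N_1,V)$. By Lemma \ref{modules}, $A':=N_1'/M'$ is therefore of the form $V'\otimes U'$. The submodules of $A$ are the $V\otimes T$ for subspaces $T\le U$, and similarly for $A'$. So our order isomorphism gives an isomorphism between the subspace lattices of $U$ and $U'$. Since $\dim U\ge3$ and $\F_r$ is a prime field, the fundamental theorem of projective geometry says that it is induced by a linear isomorphism. We use this to identify $U'$ with $U$. Then
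$$V\otimes T\ \text{ corresponds to }\ V'\otimes T\qquad\text{for every subspace } T\le U .$$

Put $E=G/M$ and $E'=G'/M'$, and fix a bijection $\chi\mapsto\chi'$ for these groups as in Proposition \ref{pairs}. Since $V$ and $V'$ are non-trivial, linear characters of $E$ and $E'$ are trivial on $A$ and $A'$. We say that $a\in A$ \emph{matches} $a'\in A'$ if
$$d_\chi(\langle a\rangle)=d_{\chi'}(\langle a'\rangle)\quad\text{for all non-linear }\chi\in\Irr(E).$$
This depends only on the conjugacy classes of $\langle a\rangle$ and $\langle a'\rangle$. Note that $0$ matches $0$.
\end{notation}

\begin{lemma}\label{exists}
Every $a\in A$ matches some $a'\in A'$.
\end{lemma}

\begin{proof}
We may assume $a\neq0$. If $\chi$ is non-linear and trivial on $A$, then $d_\chi(\langle a\rangle)=\chi(1)\ne0$. Such $\chi$ exist because $E/A=\Lambda$ is non-abelian. So Proposition \ref{pairs}(b), applied to the pair $(a,1)$, gives a subgroup $B'\le E'$ with $d_{\chi'}(B')=d_\chi(\langle a\rangle)$ for all non-linear $\chi$.

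If $\chi'$ is trivial on $A'$, then $\chi$ is trivial on $A$, so $d_{\chi'}(B')=\chi'(1)$ and $\chi'$ is trivial on $B'$. Lemma \ref{finite}(b) for $\Lambda'$ now gives $B'\le A'$. The groups $E$ and $E'$ have the same order and the same non-linear character degrees, so they have equally many linear characters. These are trivial on $\langle a\rangle$ and on $B'$, respectively. By Lemma \ref{finite}(a), $[E':B']=[E:\langle a\rangle]$. Hence $B'$ has order $r$, and we let $a'$ be a generator.
\end{proof}

\begin{lemma}\label{transfer}
Suppose that $a$ matches $a'$ and $b$ matches $b'$, and let $T\le U$. Then $\langle a\rangle$ and $\langle b\rangle$ have conjugate images in $E/(V\otimes T)$ if and only if $\langle a'\rangle$ and $\langle b'\rangle$ have conjugate images in $E'/(V'\otimes T)$. In particular, $a\in V\otimes T$ if and only if $a'\in V'\otimes T$.
\end{lemma}

\begin{proof}
By Lemma \ref{finite}(a), the first condition says that $d_\chi(\langle a\rangle)=d_\chi(\langle b\rangle)$ for all $\chi\in\Irr(E)$ that are trivial on $V\otimes T$. This is automatic for linear $\chi$. The second condition has the same description, and a non-linear $\chi$ is trivial on $V\otimes T$ if and only if $\chi'$ is trivial on $V'\otimes T$. For the last assertion, take $b=0$ and $b'=0$.
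\end{proof}

Fix a decomposition $U=S\oplus S_1$ with $\dim S=\dim S_1=n$.

\begin{lemma}\label{equivariance}
If $c\in V\otimes S$ matches $c'\in V'\otimes S$, then $(1\otimes\theta)c$ matches $(1\otimes\theta)c'$ for every $\theta\in\GL(S)$.
\end{lemma}

\begin{proof}
Write $\theta$ as a composite of isomorphisms $S\to S_1\to S$. Since $S$ and $S_1$ play symmetric roles, it suffices to prove the assertion with an isomorphism $\varphi\colon S\to S_1$ in place of $\theta$.

Put $b=(1\otimes\varphi)c$, and choose $b'$ such that $b$ matches $b'$. By Lemma \ref{transfer}, $b'\in V'\otimes S_1$. Let $T=\{s-\varphi(s):s\in S\}$. Then
$$b\equiv c\mod V\otimes T,\qquad (1\otimes\varphi)c'\equiv c'\mod V'\otimes T .$$
By the first congruence and Lemma \ref{transfer}, the groups $\langle b'\rangle$ and $\langle c'\rangle$ have conjugate images modulo $V'\otimes T$. By the second, so do $\langle b'\rangle$ and $\langle(1\otimes\varphi)c'\rangle$. These two groups lie in the submodule $V'\otimes S_1$, which meets $V'\otimes T$ trivially. So they are conjugate in $E'$, and $b$ matches $(1\otimes\varphi)c'$.
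\end{proof}

\begin{proof}[Proof of Proposition \ref{quotients}]
Identify the dual space of $S$ with the regular module $R=\F_r[\Gamma]$. Then
$$V\otimes S=\Hom(R,V),\qquad V'\otimes S=\Hom(R,V').$$
The groups $\Lambda$ and $\Lambda'$ act by composition on the left, and the maps $1\otimes\theta$ are given by composition on the right with elements of $\GL(R)$.

Choose a $\Gamma$-equivariant injection $c\colon R\to V$, and let $c$ match $c'$. By Lemma \ref{transfer}, $c'\in V'\otimes S$. An element of $V\otimes S$ is injective on $R$ exactly when it lies in no $V\otimes T$ with $T$ a proper subspace of $S$. So $c'$ is injective, again by Lemma \ref{transfer}.

Let $\gamma\in\Gamma$. The element $c\circ\gamma=\gamma\circ c$ is conjugate to $c$ in $E$, and it matches $c'\circ\gamma$ by Lemma \ref{equivariance}. Lemma \ref{transfer} with $T=0$ shows that $\langle c'\circ\gamma\rangle$ is conjugate to $\langle c'\rangle$. That is,
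\begin{equation}\label{relation}
g\circ c'=t\cdot c'\circ\gamma\qquad\text{for some }g\in\Lambda'\text{ and }t\in\F_r^* .
\end{equation}
Let $\Delta\le\Lambda'$ be the group of all $g$ that satisfy \eqref{relation} for some $t$ and some $\gamma\in\Gamma$. The element $\gamma$ is determined by $g$, because $c'$ is injective and no non-trivial element of $\Gamma$ acts on $R$ as a scalar. So $g\mapsto\gamma$ is a surjective homomorphism $\Delta\to\Gamma$. It is trivial on $\Delta\cap\ker(\Lambda'\to\Gamma')$, whose order is prime to $n$. Hence $\Gamma$ is a quotient of a subgroup of $\Gamma'$. Since $|\Gamma|=|\Gamma'|$, the two groups are isomorphic.
\end{proof}

\section{From finite quotients to isomorphism of profinite groups}\label{S:limit}

The isomorphisms of Proposition \ref{quotients} need not be compatible with each other or with the map $N\mapsto N'$. We force compatibility by labelling normal subgroups with primes.

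\begin{proposition}\label{existence}
There is an isomorphism $\alpha\colon G\to G'$ with $\alpha(N)=N'$ for all $N\in\cN(G)$.
\end{proposition}

\begin{proof}
Let $\cN_0$ be the set of $N\in\cN(G)$ with $G/N$ non-abelian. By the wreath property, $\cN_0$ is non-empty, and hence cofinal. For $N\in\cN_0$, let $\mathcal I_N$ be the finite set of isomorphisms $G/N\to G'/N'$ that carry $J/N$ onto $J'/N'$ for every $J\in\cN_0$ containing $N$. These sets form an inverse system. We claim that they are non-empty.

Let $J_1,\dots,J_s$ be the kernels of the non-linear irreducible characters of $G/N$. Choose distinct primes $p_1,\dots,p_s$ that are good for $N$, and simple $\F_{p_i}[G/N]$-modules $V_i$ of dimension at least two with kernel $J_i$. Choose $M_i\in\cC(N,V_i)$ and put $M=\bigcap M_i$. Then $V_i$ is the unique Sylow $p_i$-subgroup of $G/M$. Its centralizer is $J_i/M$, and the product of the $V_i$ is $N/M$. By Lemma \ref{modules}, the corresponding statements hold for $V_i'$, $J_i'$ and $N'$ in $G'/M'$.

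Proposition \ref{quotients} gives an isomorphism $G/M\to G'/M'$. It must carry $N/M$ onto $N'/M'$, and $J_i/M$ onto $J_i'/M'$ for all $i$. By Lemma \ref{finite}(b), every $J\in\cN_0$ that contains $N$ is an intersection of some of the $J_i$. So the induced map $G/N\to G'/N'$ lies in $\mathcal I_N$, which proves the claim.

An element of $\varprojlim\mathcal I_N$ is an isomorphism $\alpha\colon G\to G'$ with $\alpha(N)=N'$ for all $N\in\cN_0$. Finally, let $N\ne G$ be any element of $\cN(G)$. Applying \eqref{W} with two different primes, we can write $N=M_1M_2$ with $M_1,M_2\in\cN_0$. Then $\alpha(N)=M_1'M_2'=N'$.
\end{proof}

The next statement is the theorem of Jarden and Ritter \cite{JR}, adapted to our hypothesis. We follow their two steps.

\begin{proposition}\label{uniqueness}
An automorphism $\alpha$ of $G$ that preserves every open normal subgroup is inner.
\end{proposition}

\begin{proof}
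Let $p$ be good for $N$. Every simple $\F_p[G/N]$-module is of the form $N/M$, so $\alpha$ induces an isomorphism between this module and its twist by $\alpha$. Thus $\alpha$ fixes all irreducible characters, and hence all conjugacy classes, of every finite quotient of $G$.

Now put $\Gamma=G/N$, and choose $A=N/M\cong\F_p[\Gamma]$ with $p>|\Gamma|$. By the first step for $G/M$, the space $A$ is the union of the subspaces $\{a:\alpha(a)=\gamma a\}$ with $\gamma\in\Gamma$. There are fewer than $p$ of them, so one of them is all of $A$. Since $\Gamma$ acts faithfully on $A$, it follows that $\alpha$ induces conjugation by this $\gamma$ on $\Gamma$. As $N$ was arbitrary, $\alpha$ is inner by compactness.
\end{proof}

\section{From open subgroups to open normal subgroups}

In this section, $G$ has the wreath property, $G'$ is any profinite group, and $H\mapsto H'$ is an order isomorphism $\cO(G)\to\cO(G')$.

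\begin{lemma}\label{normal}
If $N\le H$ are open subgroups of $G$ and $N$ is normal in $H$, then $N'$ is normal in $H'$.
\end{lemma}

\begin{proof}
By Proposition \ref{examples}(c), we may assume that $H=G$ and $N\ne G$. Let $Q\le N$ be the subgroup for which $Q'$ is the core of $N'$ in $G'$, and let $N_0$ be the core of $Q$ in $G$. Let $p\nmid[G:N_0]$ be a prime for which \eqref{W} holds.

For a non-trivial simple $\F_p[G/N]$-module $V$, choose $M_V\in\cN(G)$ with $N/M_V\cong V$. Let $\cY$ be the set of subgroups $Y$ with $YN=G$ and $Y\cap N=M_V$. These are maximal subgroups of $G$, and there are at least two of them because $V$ is non-trivial. We claim that
\begin{equation}\label{Y}
\cY=\{Z : Z\text{ is a maximal open subgroup of } G \text{ and } Z\cap Q=M_V\cap Q\}.
\end{equation}
The inclusion $\subseteq$ is clear. Let $Z$ belong to the right hand side, and put $M_0=M_V\cap N_0$. Then $N_0/M_0\cong V$ and $Z\cap N_0=M_0$. So $ZN_0=G$, and $Z/M_0$ is a complement to the Sylow $p$-subgroup of $G/M_0$. It contains $M_V/M_0$, which is normal of order prime to $p$. Hence $Z\in\cY$.

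The group $M_V'\cap Q'$ equals $Y'\cap Q'$ for every $Y\in\cY$. So it is normalized by two distinct maximal subgroups, and is normal in $G'$. By \eqref{Y}, the set $\{Y':Y\in\cY\}$ is then stable under conjugation. Thus, for $D_V=\bigcap_{Y\in\cY}Y$, the group $D_V'$ is normal in $G'$.

The group $D_V$ is normal in $G$ and meets $N$ in $M_V$, so $D_V\le\ker V$. The intersection $D_p$ of the $D_V$ over all non-trivial simple $V$ therefore lies in $N$. It equals $\bigcap_V M_V$, and so has $p$-power index in $N$. For a second such prime $q$ we get $N=D_pD_q$. So $N'$ is the join of the normal subgroups $D_p'$ and $D_q'$.
\end{proof}

\begin{lemma}\label{index}
The map $H\mapsto H'$ preserves indices, and $G'$ has the wreath property.
\end{lemma}

\begin{proof}
Let $N$ be a proper open normal subgroup of an open subgroup $H$, and put $\Gamma=H/N$ and $\Gamma'=H'/N'$. Let $p\nmid|\Gamma||\Gamma'|$ be large, choose $M\in\cN(H)$ with $A=N/M\cong\F_p[\Gamma]$, and put $A'=N'/M'$.

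By Lemma \ref{normal}, all subgroups of $A'$ are normal. The group $A'$ is generated by its minimal subgroups. Any two of these generate their direct product, which contains $p+1$ minimal subgroups, so both have order $p$. Thus $A'$ is an $\F_p$-vector space, and corresponding subspaces of $A$ and $A'$ have equal dimension.

Submodules of $A$ correspond to submodules of $A'$. One direction is Lemma \ref{normal}. For the other, let $Y/M$ be a complement to $A$ in $H/M$, and suppose that $M\le X\le N$ with $X'$ normal in $H'$. Then $X'Y'\cap N'=X'$. So $\langle X,Y\rangle\cap N=X$, and $X$ is normal in $YN=H$.

Two distinct simple submodules are isomorphic exactly when their sum contains a third one. If both are isomorphic to $V$, the sum contains $|\End(V)|+1$ simple submodules. So an isotypic component $V^m$ of $A$ corresponds to an isotypic component $(V')^m$ of $A'$, where $\dim V'=\dim V$, and where $|\End(V')|=|\End(V)|$ if $m\ge2$. Since $m=\dim_{\End(V)}V$, we get $m\le\dim_{\End(V')}V'$ in all cases. Hence
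\begin{equation}\label{embeds}
A'\text{ embeds into }\F_p[\Gamma'],\quad\text{and so}\quad|\Gamma|\le|\Gamma'| .
\end{equation}

Suppose that $\Gamma$ has prime order $q$. Then $\Gamma'$ has prime order $q'\ge q$. If $q'>q$, choose $p\equiv1\bmod q$ with $p\not\equiv1\bmod q'$. Then $A'$ is a sum of $q$ pairwise non-isomorphic modules of dimension one. But $\Gamma'$ has only one such module over $\F_p$. So $q'=q$.

For $N\in\cN(G)$, the isomorphism between the subgroup lattices of $G/N$ and $G'/N'$ thus preserves the orders of minimal subgroups. So it matches $q$-subgroups with $q$-subgroups of the same order, and by Sylow's theorem it preserves all orders. This proves the first assertion.

Now \eqref{embeds} with $H=G$ gives $A'\cong\F_p[G'/N']$ for all large $p$. The subgroups $N'$ with $N\in\cN(G)$ and $N\ne G$ are cofinal in $\cN(G')$. By \eqref{H1}, $G'$ has the wreath property.
\end{proof}

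\begin{proposition}\label{allopen}
There is a unique isomorphism $\alpha\colon G\to G'$ with $\alpha(H)=H'$ for all $H\in\cO(G)$.
\end{proposition}

\begin{proof}
By Lemma \ref{index}, Lemma \ref{normal} also applies to the inverse map. So $H\mapsto H'$ preserves normalizers and restricts to an isomorphism $\cN(G)\to\cN(G')$. By Proposition \ref{existence}, we may assume that $G'=G$ and that $N'=N$ for all $N\in\cN(G)$.

We first show that every cyclic subgroup $H/N$ of a finite quotient $G/N$ is sent to a conjugate. Let $p$ be good for $N$, let $V$ be a simple $\F_p[G/N]$-module, and let $M\in\cC(N,V)$. The largest quotient of $H/M$ that is a $p$-group has order $|V^H|$. Our map fixes $M$ and preserves indices and normality, so $|V^H|=|V^{H'}|$. By Lemma \ref{finite}(a), $H'$ is conjugate to $H$.

Now fix $N\in\cN(G)$, put $\Gamma=G/N$, and let $H_1,\dots,H_s$ be the subgroups of $G$ that contain $N$. Choose distinct large primes $p_i$ and $M\in\cN(G)$ with $N/M\cong\bigoplus_i\F_{p_i}[\Gamma]$. Let $a_i\in\F_{p_i}[\Gamma]$ be the sum of the elements of $H_i/N$. The normalizer of $\langle a_i\rangle$ in $G/M$ is $H_i/M$. The cyclic group $\langle a_1+\dots+a_s\rangle$ is sent to its conjugate by some $g\in G$. The same $g$ then works for its Sylow subgroups $\langle a_i\rangle$, and for their normalizers. So $H_i'=gH_ig^{-1}$ for all $i$. By compactness, one $g$ works for every $N$. This proves existence.

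An automorphism of $G$ that preserves all open subgroups is conjugation by some $g$, by Proposition \ref{uniqueness}. Taking $H_i=N$ above, we see that every $N\in\cN(G)$ is the normalizer of an open subgroup. So $g\in N$ for all $N$, and $g=1$.
\end{proof}

This completes the proof of Theorem \ref{THM}.

\section{Fields and dessins}\label{appl}

We now combine Theorem \ref{THM} with the following known results.
\begin{itemize}
\item Let $K$ and $L$ be global fields, or finitely generated fields of characteristic zero. Every isomorphism $G_K\to G_L$ is induced by a unique isomorphism of separable closures that maps $K$ onto $L$. This is due to Neukirch and Uchida for global fields (\cite{U1}, \cite{U2}), and to Pop for finitely generated fields (\cite{Pop}; see \cite{Sz} for the general case).
\item For number fields, the same holds with the maximal prosolvable extensions and their Galois groups (Uchida \cite{U3}).
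\end{itemize}

\begin{proof}[Proof of Theorem \ref{FIELDS}]
The fields in question are Hilbertian (\cite{FJ}, \S13.4). By Proposition \ref{examples}, their absolute Galois groups and the maximal prosolvable quotients of these have the wreath property. Theorem \ref{THM} identifies order isomorphisms with isomorphisms of the Galois groups up to inner automorphisms. By the results just quoted, the latter correspond bijectively to isomorphisms $K\to L$.
\end{proof}

Regular dessins d'enfants correspond to the normal subgroups of finite index in the free group $F_2$, and one dessin covers another when its subgroup is contained in that of the other. Theorem \ref{THM} and Proposition \ref{examples}(b) give the following.

\begin{corollary}
Let $\Pi_1$ and $\Pi_2$ be finitely presented groups of deficiency at least two. The order isomorphisms between their posets of normal subgroups of finite index correspond bijectively to the isomorphisms $\widehat\Pi_1\to\widehat\Pi_2$ up to inner automorphisms. In particular, the poset of regular dessins has automorphism group $\Out(\widehat F_2)$. \qed
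\end{corollary}

Our last application needs no base field.

\begin{corollary}
Let $\Omega$ and $\Omega'$ be algebraically closed fields of characteristic zero. Every isomorphism $K\mapsto K'$ between their lattices of subfields is induced by a unique field isomorphism $\Omega\to\Omega'$. In particular, the lattice of subfields of $\overline\Q$ has automorphism group $G_\Q$, and that of $\C$ has automorphism group $\Aut(\C)$.
\end{corollary}

\begin{proof}
The finitely generated subfields are the compact elements of the lattice. An extension $L/K$ is finite if and only if it has finitely many intermediate fields. So if $K$ is finitely generated, then so is $K'$, and the finite extensions of $K$ correspond to those of $K'$. By Theorem \ref{THM} and the theorem of Neukirch, Uchida and Pop, there is a unique isomorphism $\sigma_K\colon\overline K\to\overline{K'}$ such that
$$\sigma_K(L)=L'\quad\text{for every finite extension } L/K .$$
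By uniqueness, $\sigma_L=\sigma_K$ whenever $L/K$ is finite.

Let $t\in\Omega$ be transcendental over $K$. Then $\sigma_{K(t)}=\sigma_{K(t^m)}$ for all $m\ge1$. For a finite extension $L/K$ we have $L=\bigcap_m L(t^m)$, and hence
$$\sigma_{K(t)}(L)=\bigcap_m L(t^m)'=L' .$$
So $\sigma_{K(t)}$ extends $\sigma_K$, again by uniqueness. It follows that the $\sigma_K$ glue to an isomorphism $\Omega\to\Omega'$. This isomorphism induces the given map on finitely generated subfields, and hence on all subfields. It is unique because each $\sigma_K$ is.
\end{proof}

\end{document}
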